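\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\osc}{\rightsquigarrow}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Small-time global control of KdV]{Small-time global controllability of the periodic KdV equation from measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the KdV equation on the torus is globally exactly controllable in $L^2$, in any prescribed time, by a force supported on a product of two measurable sets of positive measure. The force can be chosen to conserve the mass at every time if one of the two sets contains an interval. For arbitrary sets, it can be chosen to do so if the data are close to a constant in $H^{-1}$, however large they are in $L^2$. The proof uses rapid oscillations to translate the solution, and a nonlinear observability inequality to remove them.
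\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the controlled Korteweg--de Vries equation on $\T=\R/2\pi\mathbb Z$,
\begin{equation}\label{kdv}
\partial_tu+\partial_x^3u+u\partial_xu=f\,\mathbf 1_{E_T\times F},\qquad (t,x)\in[0,T]\times\T,
\end{equation}
where $E_T\subset[0,T]$ and $F\subset\T$ are measurable and have positive measure. All functions are real-valued. For the Cauchy problem we refer to \cite{Bo,CKSTT,KT,KV}, and for the control theory of the equation to \cite{Cor,RoZ}.

We have two aims. The first is to control \eqref{kdv} between states of arbitrary size in a time fixed in advance. The second is to do so while conserving the mass.

\subsection{Mass-conserved controllability}
Write $\av{p}$ for the mean of $p$ over $\T$, and $\av{p}_F$ for its mean over $F$. A force is \emph{conservative} if its spatial mean vanishes for almost every $t$. The conservative forces supported in $E_T\times F$ are exactly the functions
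\[
\mathcal L(h)\mathbf 1_{E_T\times F},\qquad \mathcal L(h)=|F|^{-1}\mathbf 1_F\,\big(h-\av{h}_F\big).
\]

For $E_T=[0,T]$ and $F$ open, Russell and Zhang \cite{RuZ} proved exact controllability near constants by conservative forces. Laurent, Rosier and Zhang \cite{LRZ} extended this to large data, in a time that depends on their size. Niu, Wang and Xiang \cite[Theorem 1.1]{NWX} proved the local result for arbitrary $E_T$ and $F$, for data close to a constant in $L^2$. See \cite{BZ} for Schr\"odinger observability from space-time measurable sets, and \cite{CXZZ} for local stabilization of KdV along trajectories.

The small-time global results that we know of use a control acting on the whole domain. Chapouly \cite{Cha} adds a spatially uniform force to boundary controls on an interval. Chen \cite{Che} obtains approximate controllability with finitely many Fourier modes. The controls in \cite{BDP,Ne}, for related dispersive equations, are bilinear. To our knowledge, it has remained open whether the time in \cite{LRZ} can be chosen independently of the data, even when $E_T=[0,T]$ and $F$ is an interval.

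\subsection{Main result}

\begin{theorem}\label{main}
Let $T>0$, and let $E_T\subset[0,T]$ and $F\subset\T$ be measurable sets of positive measure.
\begin{enumerate}
\item[(i)] For all $u_0,u_1\in L^2(\T)$ there is $f\in L^2((0,T)\times\T)$ such that the solution $u\in C([0,T];L^2(\T))$ of \eqref{kdv} with $u(0)=u_0$ satisfies $u(T)=u_1$.
\item[(ii)] If $\av{u_0}=\av{u_1}=M$, one can take $f=\mathcal L(h)$ with $h\in L^2((0,T)\times\T)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $F$ contains an interval;
\item[(b)] $E_T$ contains an interval;
\item[(c)] $\|u_0-M\|_{H^{-1}}+\|u_1-M\|_{H^{-1}}<\delta$, where $\delta=\delta(M,E_T,F)>0$.
\end{enumerate}
\end{enumerate}
\end{theorem}

In (i), (a) and (b) there is no restriction on the size of the data or on $T$. Either of (a) and (b) answers the question above at the $L^2$ level. Case (c) strengthens \cite[Theorem 1.1]{NWX} in its full generality, since it allows arbitrarily large $L^2$ norms.

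\begin{remark}
One case is left open. If neither set contains an interval and the data are large in $H^{-1}$, we obtain exact controllability, but not by a conservative force. The proof gives no bound on the cost of the control.
\end{remark}

\begin{remark}
Restricting to $\T\setminus F$ and rescaling shows that, on any bounded interval, any two $L^2$ states are joined in any positive time by a solution of the unforced equation. No interior force as in \cite{Cha} is involved.
\end{remark}

\subsection{Strategy of the proof}

\subsubsection*{Step 1: nonlinear observability}
In Section \ref{sec:obs} we show that a solution of KdV is observed from $F$ in $L^2$, up to its $H^{-1}$ norm. The constants are uniform on bounded sets of $H^{-1}$ and for arbitrarily short times.

\subsubsection*{Step 2: regularization}
In Section \ref{sec:reg} we use this inequality to imitate a parabolic damping by impulses supported in $E_T\times F$. The impulses bring the $L^2$ norm down to a multiple of the $H^{-1}$ norm.

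\subsubsection*{Step 3: translations}
Add $\partial_xr+r^2$ to the state, where $r$ is supported in $F$ and oscillates rapidly. The low frequencies then move as if a constant had been added on the whole torus, so they are translated. Step 2 removes the oscillation afterwards. This is done in Section \ref{sec:trans}.

\subsubsection*{Step 4: global control}
Translations make every translate of $F$ available as a control region. In Section \ref{sec:global} we deduce that every state can be brought near a constant, and we finish with the local theorem of \cite{NWX}.

\subsection{Relation to earlier methods}
The drift caused by oscillations is the phenomenon behind Molinet's ill-posedness theorem \cite{Mo}, and Lemma \ref{drift} is a version of it. Using a large drift for control follows Coron's return method \cite{Cor} and its application in \cite{Cha}. Conjugating the flow by a large impulse is a device of Agrachev and Sarychev \cite{AS}. The Gardner transform is from \cite{MGK}, and we use its large parameter as a frequency scale in the manner of Killip and Vi\c{s}an \cite{KV}. The observability inequality combines Kato's identity \cite{Ka} with the smoothing estimates of \cite{KPV}. What is new is that the oscillations can be created and removed from a merely measurable set, without disturbing the state elsewhere.

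\section{Nonlinear observability from measurable sets}\label{sec:obs}

\subsection{Setting}
From now on we work with $q=-u/6$ and the equation
\begin{equation}\label{q}
\mathcal Kq:=q_t+q_{xxx}-6qq_x=f .
\end{equation}
Put $E=E_T$, and let $E^*$ be the set of density points of $E$ that lie in $E$. A \emph{control} is an $L^2$ function supported in $E\times F$. We write $\|\cdot\|$ for the $L^2(\T)$ norm, $\|p\|_{H^{-s}}=\|(1-\partial_x^2)^{-s/2}p\|$, and $\tau_ap=p(\cdot+a)$. Elements of $L^2(F)$ are extended by zero.

Shrinking $F$, we assume that it is compact and that each of its nonempty relatively open subsets has positive measure. In case (a) we take $F$ to be a closed interval.

We use three known facts.
\begin{enumerate}
\item[(W1)] For $q(0)\in L^2$ and $f\in L^2_{t,x}$, equation \eqref{q} has a solution in $C_tL^2_x$, unique in the Bourgain class. It depends continuously on the data and is smooth for smooth data. Existence persists if $f$ also contains a bounded linear feedback on $L^2$ with mean-zero range. See \cite{Bo,CKSTT,LRZ}; the mean is removed by a Galilean change of variables.
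\item[(W2)] For $f=0$, distributional solutions are unique in $C_tL^2_x$ \cite{BIT}.
\item[(W3)] The unforced flow $(t,p)\mapsto\Phi_tp$ extends continuously to $\R\times H^{-1}(\T)\to H^{-1}(\T)$ \cite{KT}.
\end{enumerate}
By (W1), we may compute with regular solutions and then pass to the limit.

A \emph{kicked solution} on $[s,t]$ follows $\Phi$, except at finitely many times in $E^*\cap[s,t)$, where a function $\phi\in L^2(F)$ is added to it. It is \emph{conservative} if every kick $\phi$ has mean zero.

\begin{lemma}\label{kick}
\begin{enumerate}
\item[(i)] The final state of a kicked solution is an $L^2$ limit of final states of solutions of \eqref{q} with controls. These have the same initial state and the same final mean. The controls are conservative if the kicks are.
\item[(ii)] Every $\phi\in H^{-1}(\T)$ supported in $F$ is an $H^{-1}$ limit of functions in $L^2(F)$ with the same mean.
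\end{enumerate}
\end{lemma}

\begin{proof}
(i) Replace a kick $\phi$ at time $s$ by the force $\sigma'(t)\phi$ on $[s,s+\eta]$, where $\sigma(t)=|E\cap[s,t]|/|E\cap[s,s+\eta]|$. Suppose that $q(s)\to p$ in $L^2$ as $\eta\to0$. The identity $\frac d{dt}\|q\|^2=2\sigma'\int q\phi$ bounds $q$ in $L^2$. The equation then gives $q(t)-p-\sigma(t)\phi\to0$ in $H^{-3}$, uniformly on $[s,s+\eta]$. Inserting this in the identity gives $\|q(s+\eta)\|\to\|p+\phi\|$, so $q(s+\eta)\to p+\phi$ in $L^2$. Conclude by (W1) and induction on the number of kicks.

(ii) A function in $H^1$ that annihilates $L^2(F)$ vanishes at every point of $F$. It therefore lies in the $H^1$ closure of $C_c^\infty(\T\setminus F)$, and it annihilates $\phi$. Apply the Hahn--Banach theorem, and correct the mean by a small multiple of $\mathbf 1_F$.
\end{proof}

\subsection{The Gardner transform}
For $\kappa\ge1$ let $R_\kappa=(2\kappa+\partial_x)^{-1}$, so that $\|R_\kappa p\|\le\|p\|_{H^{-1}}\le2\kappa\|R_\kappa p\|$. Consider the equation
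\begin{equation}\label{ric}
w_x+2\kappa w+w^2=p .
\end{equation}

\begin{lemma}\label{gardner}
There are absolute constants $\nu_0,C>0$ with the following properties. If $\|R_\kappa p\|\le\nu_0\sqrt\kappa$, then \eqref{ric} has a unique solution $w=w_\kappa(p)$ with $\|w\|\le2\nu_0\sqrt\kappa$. Put $\nu=\|w\|/\sqrt\kappa$ and $\En_\kappa(p)=\|w\|^2$, and let $Z$ solve $-Z'+2(\kappa+w)Z=2w$. For $p$ and $p+\phi$ in this domain,
\begin{gather}
\|w-R_\kappa p\|\le C\nu\|w\|\le\tfrac12\|w\|,\qquad
\|w_\kappa(p+\phi)-w\|\le2\|\phi\|_{H^{-1}},\label{g1}\\
\Big|\En_\kappa(p+\phi)-\En_\kappa(p)-\int Z\phi\Big|\le C\|\phi\|_{H^{-1}}^2.\label{g2}
\end{gather}
If $p\in L^2$, then
\begin{equation}\label{g3}
\|w_x\|+\kappa\|w\|+\|Z''\|\le C\|p\|,\qquad
\|w_x-p\|+\|Z''+2p\|\le C\kappa\|w\|+C\nu\|p\| .
\end{equation}
\end{lemma}

\begin{proof}
The operator $R_\kappa$ and its adjoint map $L^1\to L^2$ and $L^2\to L^\infty$ with norm at most $C\kappa^{-1/2}$. Hence $w+R_\kappa(w^2)=R_\kappa p$ is solved by contraction. The first two derivatives of $w$ with respect to $R_\kappa p$ are bounded by $2$ and $C\kappa^{-1/2}$. Linearizing \eqref{ric} shows that $Z$ is the gradient of $\En_\kappa$. This proves \eqref{g1} and \eqref{g2}.

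If $p\in L^2$, then $\|w\|_\infty\le C\kappa^{-1/2}\|p\|$, so $\|w^2\|\le C\nu\|p\|$. The bounds on $w$ follow from \eqref{ric}. From $Z=2R_\kappa^*(w(1-Z))$ we get $\|Z\|_\infty\le C\nu$ and $\|Z'\|\le C\|w\|$. The bounds on $Z''$ follow from
\[
Z''=2\kappa Z'-2w_x(1-Z)+2wZ'.\qedhere
\]
\end{proof}

For $m\in\R$ and $w=w_\kappa(d)$ we have the Gardner identity
\begin{equation}\label{gid}
\begin{gathered}
(\partial_x+2\kappa+2w)(w_t+w_{xxx}-N_x)=d_t+d_{xxx}-6(d+m)d_x,\\
N=6mw+6\kappa w^2+2w^3 .
\end{gathered}
\end{equation}
The first factor on the left is invertible. So if $m+d$ follows $\Phi$, then $\int w_\kappa(d)$ and $\En_\kappa(d)$ are conserved, as is $\|d\|$. We always take $\kappa$ so large that $\nu\ll\nu_0$. These conservation laws then keep $d$ in the domain of $w_\kappa$.

\subsection{The observability inequality}
Below, $C_\kappa$ denotes a constant that may depend on $B$, $F$, $m$ and $\kappa$.

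\begin{proposition}\label{obs}
Given $B\ge1$, there are $C_1,\kappa_1\ge1$ and $\theta>0$, depending only on $B$ and $F$, such that the following holds. Let $\kappa\ge\kappa_1$, let $I$ be an interval with $|I|\le1$, and let $F'\subset F$ satisfy $|F\setminus F'|\le\theta$. Suppose that on $I$
\[
d_t+d_{xxx}-6(d+m)d_x=\mathcal H_{xx},\qquad
\|w_\kappa(d)\|\le\varepsilon\le B,\qquad
\Gamma:=\|\mathcal H\|_{L^2(I\times\T)}\le1 .
\]
Then
\[
\int_I\|d\|^2\,dt\le C_1\int_I\|d\|_{L^2(F')}^2\,dt+C_\kappa(\varepsilon^2+\Gamma^2).
\]
\end{proposition}

\begin{proof}
Put $X=\|w_x\|_{L^2(I\times\T)}$. By \eqref{gid},
\[
w_t+w_{xxx}=(N+\mathcal H)_x+G,\qquad
(\partial_x+2\kappa+2w)G=-2(\kappa+w)\mathcal H_x .
\]
Writing $w\mathcal H_x=(w\mathcal H)_x-w_x\mathcal H$ gives $\|G\|\le C(\kappa+\varepsilon+\|w_x\|)\|\mathcal H\|$. Also $\|w\|_\infty^2\le C\varepsilon(\|w_x\|+\varepsilon)$. Hence
\begin{equation}\label{NG}
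\|N\|_{L^2_{t,x}}+\|G\|_{L^1_tL^2_x}\le CB^2X+C_\kappa(\varepsilon+\Gamma).
\end{equation}

\emph{Step 1: no concentration in space.} On the real line one has \cite[Theorem 3.5]{KPV}
\[
\|\partial_xe^{-t\partial_x^3}\varphi\|_{L^\infty_xL^2_t}\le C\|\varphi\|_{L^2},\qquad
\Big\|\partial_x^2\int_0^te^{-(t-s)\partial_x^3}g(s)\,ds\Big\|_{L^\infty_xL^2_t}\le C\|g\|_{L^1_xL^2_t}.
\]
Fix $\zeta\in C_c^\infty(\R)$ equal to $1$ near $[0,2\pi]$. Then
\[
(\partial_t+\partial_x^3)(\zeta w)=\partial_x\big(\zeta(N+\mathcal H)+3\zeta'w_x\big)+\big(\zeta'''w-\zeta'(N+\mathcal H)+\zeta G\big).
\]
Apply the second estimate to the first term. Apply the first estimate to the initial value and, by Minkowski's inequality, to the second term. With \eqref{NG} this gives
\begin{equation}\label{noconc}
\sup_x\|w_x(\cdot,x)\|_{L^2(I)}\le C_0X+C_\kappa(\varepsilon+\Gamma),
\end{equation}
where $C_0\ge1$ depends only on $B$.

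\emph{Step 2: observation from an interval.} Near a density point of $F$, choose an interval $J$ with $|J\setminus F|\le\theta:=|J|/(64\pi C_0^2)$. Let $\chi$ be periodic with $\chi'=\frac1{2\pi}-\varphi_J$, where $\varphi_J\in C_c^\infty(J)$, $0\le\varphi_J\le2/|J|$ and $\int\varphi_J=1$. Kato's identity reads
\[
\frac d{dt}\int\chi w^2+3\int\chi'w_x^2
=\int\chi'''w^2-\int\chi'(6mw^2+8\kappa w^3+3w^4)+2\int\chi w(\mathcal H_x+G).
\]
After integration over $I$, all terms except the one in $w_x^2$ are bounded by $C_\kappa(\varepsilon+\Gamma)(X+\varepsilon+\Gamma)$. Therefore
\[
X^2\le\frac{8\pi}{|J|}\int_I\int_Jw_x^2+C_\kappa(\varepsilon^2+\Gamma^2).
\]

\emph{Step 3.} Since $|J\setminus F'|\le2\theta$, estimate \eqref{noconc} bounds the contribution of $J\setminus F'$ by $X^2/2+C_\kappa(\varepsilon^2+\Gamma^2)$. Thus
\[
X^2\le\frac{16\pi}{|J|}\int_I\int_{F'}w_x^2+C_\kappa(\varepsilon^2+\Gamma^2).
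\]
Finally, $\|w_x-d\|\le C\kappa\varepsilon+CB\kappa^{-1/2}\|d\|$ by \eqref{g3}. The last term is absorbed if $\kappa_1$ is large.
\end{proof}

\section{Regularization in the rough setting}\label{sec:reg}

\subsection{A damping operator supported in $F$}

\begin{lemma}\label{T}
Let $\gamma\in(0,1)$. For all small $\rho>0$ there are a set $F_\rho\subset F$ and a linear operator $T_\rho:L^2\to H^2$ such that $|F\setminus F_\rho|\to0$ as $\rho\to0$, and $H=T_\rho g$ satisfies
\[
H''\in L^2(F),\qquad
\|H\|+\rho^2\|H''\|\le C\|g\|_{L^2(F_\rho)},\qquad
\|H-\rho^2H''-\mathbf 1_{F_\rho}g\|\le\gamma\|g\| .
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Let $L$ be large and $\vartheta<1/2$ small, and put
\[
F_\rho=\{x\in F:\ |[x-(L+3)\rho,x+(L+3)\rho]\setminus F|\le\vartheta\rho\}.
\]
By Lebesgue's density theorem, $|F\setminus F_\rho|\to0$.

Cut off $\frac12e^{-|x|}$ smoothly to obtain a function $k$ supported in $[-L,L]$ with $k-k''=\delta_0+e$, where $|e|\le Ce^{-|x|}\mathbf 1_{L/2\le|x|\le L}$. Write $k_\rho=\rho^{-1}k(\cdot/\rho)$, and likewise for $e$. Put
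\[
g_0=\mathbf 1_{F_\rho}g,\qquad H_0=k_\rho*g_0,\qquad z=(k_\rho-e_\rho)*g_0 .
\]
Then $\rho^2H_0''=z-g_0$.

Partition $\T$ into intervals $Q$ with lengths in $[\rho,2\rho]$. The exponential bound on the kernels gives $\sum_Q\rho\sup_Q|z|^2\le C\|g_0\|^2$. If $z$ does not vanish on $Q$, then $|Q\setminus F|\le\vartheta\rho$. Hence $\|\mathbf 1_{F^c}z\|\le C\sqrt\vartheta\,\|g_0\|$.

On each such $Q$ choose an affine function $\ell_Q$ so that $y_Q=\mathbf 1_Q(\mathbf 1_{F^c}z-\mathbf 1_F\ell_Q)$ is orthogonal to all affine functions. Since $|Q\cap F|\ge|Q|/2$, we have $\|y_Q\|\le C\|z\|_{L^2(Q\setminus F)}$. Moreover $y_Q=\rho^2W_Q''$, with $W_Q\in H^2_0(Q)$ and $\|W_Q\|\le C\|y_Q\|$.

Set $H=H_0-\sum_QW_Q$. Then $H''$ vanishes off $F$, the first estimate holds, and
\[
\|H-\rho^2H''-g_0\|\le C(e^{-L/2}+\sqrt\vartheta)\|g_0\| .
\]
Choose $L$ and $\vartheta$ in terms of $\gamma$.
\end{proof}

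Our Lyapunov function is $V_\rho(d)=\En_\kappa(d)+\rho^2\|d\|^2$. For $H=T_\rho d$, its derivative in the direction $H''$ is
\[
DV_\rho(d)H''=-2\int d\,(H-\rho^2H'')+\int(Z''+2d)H .
\]
By \eqref{g3} and Lemma \ref{T},
\begin{equation}\label{desc}
DV_\rho(d)H''\le-2\|d\|_{L^2(F_\rho)}^2+C(\gamma+\nu)\|d\|^2+C\kappa\|w\|\,\|d\|,
\end{equation}
with $C$ absolute.

\subsection{From $H^{-1}$ to $L^2$}

\begin{proposition}\label{reg}
Let $B\ge1$ and $m\in\R$, and let $\kappa$ be large in terms of $B$ and $F$. There is $c_0>0$ with the following property. For every $\eta\in(0,1]$ and every interval $I=[t_0,t_1]$ with $|I|\le1$ and $|I\setminus E|\le c_0|I|$, there is a constant $A$ such that, whenever
\[
d_0\in L^2,\qquad \En_\kappa(d_0)\le\varepsilon^2,\qquad 0<\varepsilon\le B/2,
\]
there is a conservative kicked solution $m+d$ on $I$ with $d(t_0)=d_0$ and
\[
\sup_I\En_\kappa(d)\le2\varepsilon^2,\qquad \|d(t_1)\|\le A\varepsilon .
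\]
Moreover, for every $\kappa'\ge\kappa$,
\begin{equation}\label{gain}
\En_\kappa(d(t_1))\le\En_\kappa(d_0)+\eta\varepsilon^2-c_0\big(\En_{\kappa'}(d_0)-\En_{\kappa'}(d(t_1))\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $C_1$ and $\theta$ be as in Proposition \ref{obs}. Choose $\gamma$ small and $\kappa$ large so that $C(\gamma+\nu)\le1/(8C_1)$ in \eqref{desc} whenever $\|w\|\le B$. All $\rho$ below will be so small that Lemma \ref{T} applies and $|F\setminus F_\rho|\le\theta$.

\emph{Step 1: one kick.} Call an interval $W\subset I$ \emph{good} if $|W\setminus E|\le|W|/(4C_1)$. Suppose that $m+d$ follows $\Phi$ on a good interval $W$, with $V_\rho(d)\le2\varepsilon^2$ and $\|d\|=D$. Suppose also that $|W|D^2\ge C_2\varepsilon^2$, where $C_2$ is a large constant of type $C_\kappa$.

Proposition \ref{obs} gives $\int_W\|d\|^2_{L^2(F_\rho)}\ge|W|D^2/(2C_1)$. The set $W\setminus E$ contributes at most half of this lower bound. So at some time in $W\cap E^*$ we have $\|d\|_{L^2(F_\rho)}^2\ge D^2/(4C_1)$. Since $D^2\ge C_2\varepsilon^2$, at this time \eqref{desc} gives $DV_\rho(d)H''\le-D^2/(4C_1)$.

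Apply the conservative kick $\phi=\sigma\rho^2H''$. From $\|H'\|^2\le\|H\|\|H''\|$ we get
\[
\|\phi\|_{H^{-1}}^2+\rho^2\|\phi\|^2\le C\sigma^2\rho^2D^2 .
\]
For a fixed small $\sigma$, estimates \eqref{g2} and \eqref{g3} now yield
\begin{equation}\label{onekick}
V_\rho(d+\phi)\le V_\rho(d)-c_1\rho^2D^2,\qquad
|\En_{\kappa'}(d+\phi)-\En_{\kappa'}(d)|\le C\rho^2D^2 .
\end{equation}
Here $c_1>0$ depends only on $C_1$, and $C$ is independent of $\kappa'\ge\kappa$.

\emph{Step 2: iteration.} Choose $j_*\ge1$ with $\|d_0\|\le2^{j_*}A\varepsilon$. We run stages $j=j_*,j_*-1,\dots,1$. Stage $j$ begins with $\|d\|\le2^jA\varepsilon$, and it ends as soon as $\|d\|\le2^{j-1}A\varepsilon$. It uses
\[
\rho_j^2=\tfrac13\eta A^{-2}2^{-5j/2},\qquad l_j=4C_2A^{-2}4^{-j}.
\]
During stage $j$ we pass through consecutive intervals of length $l_j$. In each good one we apply Step 1 with $\rho=\rho_j$. In the others we do nothing.

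At the beginning of stage $j$ we have $V_{\rho_j}\le\En_\kappa+\frac13\eta\varepsilon^22^{-j/2}$. During the stage $V_{\rho_j}$ does not increase. Since $\sum_{j\ge1}2^{-j/2}<3$, the bound $V_{\rho_j}\le2\varepsilon^2$ holds throughout, and
\begin{equation}\label{sum}
\En_\kappa(d)+c_1\sum_{\text{kicks}}\rho^2D^2\le\En_\kappa(d_0)+\eta\varepsilon^2 .
\end{equation}

Each kick in stage $j$ lowers $V_{\rho_j}$ by at least $c_1\eta\varepsilon^22^{-j/2}/12$. So the stage contains at most $24\cdot2^{j/2}/(c_1\eta)$ kicks. The good intervals of all stages thus have total length at most $C_\kappa\eta^{-1}A^{-2}$. This and $l_1$ are at most $|I|/4$ if $A$ is large. The other intervals have total length at most $4C_1c_0|I|$, which is at most $|I|/4$ if $c_0$ is small. Hence the process ends inside $I$, and we follow $\Phi$ until $t_1$.

Finally, \eqref{gain} follows from \eqref{sum} and the second bound in \eqref{onekick}, after decreasing $c_0$.
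\end{proof}

\section{Translations by oscillating controls}\label{sec:trans}

\subsection{The drift caused by oscillations}

\begin{definition}
We write $p_n\osc(p,c)$ if there are $r_n\rightharpoonup0$ in $L^2$ such that
\[
\av{r_n^2}\to c,\qquad p_n-p-\partial_xr_n-r_n^2\to0\ \text{ in }H^{-1}.
\]
\end{definition}

In this case $\av{p_n}\to\av p+c$. If $c=0$, then $p_n\to p$ in $H^{-1}$.

For fixed $w\in L^2$, the product $(\kappa+w)r_n$ tends to zero weakly in $L^1$, hence strongly in $H^{-1}$. So \eqref{ric} and \eqref{g1} give, for every large $\kappa$,
\begin{equation}\label{wn}
w_\kappa(p_n)-w_\kappa(p)-r_n\to0\quad\text{in }L^2 .
\end{equation}
Conversely, if $w_\kappa(p_n)\rightharpoonup w$ and $r_n=w_\kappa(p_n)-w$ satisfies $\av{r_n^2}\to c$, then $p_n\osc(w_x+2\kappa w+w^2,c)$.

\begin{lemma}\label{drift}
If $p_n,p\in L^2$ and $p_n\osc(p,c)$, then $\Phi_tp_n\osc(\tau_{6ct}\Phi_tp,c)$ for every $t$.
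\end{lemma}

\begin{proof}
Fix a large $\kappa$ and put $v_n=\kappa+w_\kappa(\Phi_tp_n)$. The norm $\|v_n(t)\|$ is independent of $t$ and converges as $n\to\infty$. By \eqref{gid} there is a function $\Theta_n$ on $\R\times\R$ with $\partial_x\Theta_n=2v_n$ and $\Theta_n(0,0)=0$ that solves
\[
P(\Theta):=\Theta_t+\Theta_{xxx}-\tfrac12\Theta_x^3+6\kappa^2\Theta_x=0 .
\]
Consequently both $Y=e^{\Theta_n}$ and $Y=e^{-\Theta_n}$ satisfy
\begin{equation}\label{Y}
Y_t+Y_{xxx}=6\partial_x\big((v_n^2-\kappa^2)Y\big).
\end{equation}

\emph{Step 1: compactness.} The oscillation of $\Theta_n(t,\cdot)$ on a bounded interval is uniformly bounded. Testing \eqref{Y} against a bump function $\chi\ge0$ gives $|\frac d{dt}\int\chi Y|\le C\int\chi Y$. Thus $e^{\pm\Theta_n}$ are locally bounded in $L^\infty_tH^1_x$, with time derivatives locally bounded in $L^\infty_tH^{-2}_x$.

Along a subsequence, $\Theta_n\to\Theta$ locally uniformly, and $v_n(t)\rightharpoonup v(t)$ for every $t$. Also $(v_n-v)^2$ converges weakly to a space-time measure $\mu$. It follows that $\Phi_tp_n\osc(q(t),c(t))$, where
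\[
q=v_x+v^2-\kappa^2,\qquad \av{q(t)}+c(t)=\av p+c .
\]

\emph{Step 2: regularity of the limit.} For large $\kappa'$, the conservation of $\int w_{\kappa'}$ and \eqref{wn} give $\int w_{\kappa'}(q(t))=\int w_{\kappa'}(p)$. Integrating \eqref{ric}, we obtain
\[
\int q(t)-\int p=\En_{\kappa'}(q(t))-\En_{\kappa'}(p).
\]
The right side tends to zero as $\kappa'\to\infty$, so both sides vanish. Hence $c(t)=c$. By \eqref{g1},
\[
\|q(t)\|=\lim_{\kappa'\to\infty}2\kappa'\|R_{\kappa'}q(t)\|=\lim_{\kappa'\to\infty}2\kappa'\En_{\kappa'}(p)^{1/2}=\|p\| .
\]
Thus $v\in L^\infty_tH^1_x$. Since $q$ is weakly continuous with constant norm, $q\in C_tL^2_x$. The time slices of $\mu$ have mass $2\pi c$.

\emph{Step 3: identification.} In the limit, $e^{\pm\Theta}$ satisfy \eqref{Y} with $v_n^2$ replaced by $v^2+\mu$. Locally, these functions lie in $L^\infty_tH^2_x$ and every term of the equations lies in $L^\infty_tH^{-2}_x$. We may therefore multiply by $e^{\mp\Theta}$ and use the chain rule. This gives
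\[
\pm\big(P(\Theta)-6\mu\Theta_x\big)=6\mu_x .
\]
Both signs hold, so $\mu_x=0$. Hence $\mu=c$, and $v_t+v_{xxx}=6(v^2-\kappa^2+c)v_x$.

Identity \eqref{gid} remains valid for $v\in L^\infty_tH^1_x$, as one sees by mollifying in $x$. It yields $q_t+q_{xxx}=6(q+c)q_x$. By (W2), $q(t)=\tau_{6ct}\Phi_tp$. This limit does not depend on the subsequence.
\end{proof}

\subsection{Removing the oscillations}

\begin{proposition}\label{remove}
Let $s\in E^*$, $p_n\in L^2$ and $p_n\osc(p,c)$. Along a subsequence, there are times $t_n\downarrow s$ and conservative kicked solutions $q_n$ on $[s,t_n]$ such that $q_n(s)=p_n$ and $q_n(t_n)\to p'$ in $H^{-1}$. The difference $p'-p$ is supported in $F$ and has mean $c$.
\end{proposition}

\begin{proof}
Choose $\varepsilon\ge1$ with $8\sup_n\|p_n\|_{H^{-1}}^2\le\varepsilon^2$. Put $B=2\varepsilon$ and $m=0$, and fix $\kappa$ so large that \eqref{wn} and Proposition \ref{reg} apply.

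Consider all sequences of conservative kicked solutions $q_n$ on intervals $[s,t_n]$ with $t_n\downarrow s$, issued from a subsequence of $(p_n)$, and satisfying $\sup_t\En_\kappa(q_n)\le2\varepsilon^2$. Let $e_*\le\varepsilon^2/2$ be the infimum of $\liminf_n\En_\kappa(q_n(t_n))$ over this class. By a diagonal argument, some sequence satisfies $\En_\kappa(q_n(t_n))\to e_*$. Passing to a subsequence, $q_n(t_n)\osc(p',c')$.

\emph{Step 1: $c'=0$.} Fix $\eta\in(0,1]$ and a small $l>0$. Since $s$ is a density point, $I=[s+l,s+2l]$ satisfies the hypothesis of Proposition \ref{reg}. For large $n$, continue $q_n$ by $\Phi$ up to time $s+l$, and apply that proposition on $I$.

For large $\kappa'$, \eqref{wn} gives $\liminf_n\En_{\kappa'}(q_n(t_n))\ge2\pi c'$, while \eqref{g3} gives $\En_{\kappa'}(q_n(s+2l))\le C(A\varepsilon/\kappa')^2$. Letting $n\to\infty$ and then $\kappa'\to\infty$ in \eqref{gain}, we find
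\[
\limsup_n\En_\kappa(q_n(s+2l))\le e_*+\eta\varepsilon^2-2\pi c_0c' .
\]
The constant $c_0$ is independent of $\eta$ and $l$. If $c'>0$, a diagonal argument with $\eta,l\to0$ contradicts the definition of $e_*$. Thus $q_n(t_n)\to p'$ in $H^{-1}$. The kicks are conservative, so $\av{p'}=\av p+c$.

\emph{Step 2: $p'=p$ off $F$.} Let $\Omega$ be an open interval disjoint from $F$. For a state $q$ and $x,y\in\Omega$, put
\[
S_q(x,y)=\psi(x)\psi(y)\int_y^x\psi^{-2},\qquad \psi(x)=\exp\int^x\big(\kappa+w_\kappa(q)\big).
\]
As a function of $x$, it solves $S_{xx}=(q+\kappa^2)S$ with $S=0$ and $S_x=1$ at $x=y$. Hence it depends only on $q|_\Omega$, and kicks do not change it. Conversely, $S_q^2$ determines $q|_\Omega$, because $S>0$ and $q+\kappa^2=(S_x/S)_x+(S_x/S)^2$ for $x>y$.

Under KdV, the Lax equation $\varphi_t=(2q-4\kappa^2)\varphi_x-q_x\varphi$ preserves the solutions of $\varphi_{xx}=(q+\kappa^2)\varphi$ and their Wronskians. Write $S=\varphi_1(x)\varphi_2(y)-\varphi_2(x)\varphi_1(y)$ with two such solutions. A direct computation gives
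\[
\partial_tS^2=\sum_{z\in\{x,y\}}\Big(-\partial_z^3S^2+6\partial_z\big(S_z^2-\kappa^2S^2\big)\Big).
\]
The bound on $\En_\kappa(q_n)$ bounds $S_{q_n}$ in $H^1(\Omega^2)$. Therefore $S^2_{q_n(t_n)}-S^2_{p_n}=O(t_n-s)$ in the sense of distributions. Weak convergence of $w_\kappa$ implies uniform convergence of $S$. So $S_{p'}^2=S_p^2$, and $p'=p$ on $\Omega$.
\end{proof}

\subsection{Realizing translations}
Let $\mathcal R(p;s,t)$ be the $H^{-1}$ closure of the set of final states of kicked solutions on $[s,t]$ issued from $p$. Let $\mathcal R^0(p;s,t)$ be the same set for conservative kicks. By (W3), $p'\in\mathcal R(p;s,s')$ and $p''\in\mathcal R(p';s',t)$ imply $p''\in\mathcal R(p;s,t)$. The same holds for $\mathcal R^0$.

\begin{lemma}\label{pulse}
Let $p\in L^2$, $\phi,\phi'\in L^2(F)$ and $c>0$. Let $s<s'<t$ with $s,s'\in E^*$. Then
\[
\Phi_{t-s'}\Big(\tau_{6c(s'-s)}\Phi_{s'-s}(p+\phi)+\phi'\Big)\in\mathcal R(p;s,t).
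\]
If $\av\phi=-c$ and $\av{\phi'}=c$, this state belongs to $\mathcal R^0(p;s,t)$.
\end{lemma}

\begin{proof}
Let $r_n$ be the multiple of $\mathbf 1_F\cos nx$ with $\av{r_n^2}=c$. By Lemma \ref{kick}(ii), choose $\phi_n\in L^2(F)$ of mean $c$ with $\phi_n-\partial_xr_n-r_n^2\to0$ in $H^{-1}$. At time $s$ apply the kick $\phi+\phi_n$.

By Lemma \ref{drift}, the states $p_n$ at time $s'$ satisfy $p_n\osc(\bar p,c)$, where $\bar p=\tau_{6c(s'-s)}\Phi_{s'-s}(p+\phi)$. Proposition \ref{remove} steers them to states converging to some $p'$, at times $t_n\downarrow s'$. By (W3) we may assume that $t_n\in E^*$.

The distribution $\bar p+\phi'-p'$ is supported in $F$. At time $t_n$ apply a kick that approximates it and has the same mean, and conclude by (W3). The first and last kicks have means $\av\phi+c$ and $\av{\phi'}-c$. All the others are conservative.
\end{proof}

Call a continuous map $\mathcal T:L^2\to L^2$ \emph{realizable} if $\Phi_{t-s}\mathcal Tp\in\mathcal R(p;s,t)$ for all $p\in L^2$, $s\in E^*$ and $t>s$. Define \emph{conservatively realizable} maps using $\mathcal R^0$. Both classes are closed under composition. Indeed, $\Phi_{t-s'}\mathcal T'\Phi_{s'-s}\mathcal Tp$ is reachable for $s'\in E^*\cap(s,t)$, and we may let $s'\downarrow s$.

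\begin{proposition}\label{translate}
Every translation $\tau_a$ is realizable. If $F$ is an interval, it is conservatively realizable.
\end{proposition}

\begin{proof}
By composition it suffices to treat small $a>0$. Put $c=a/(6(s'-s))$. The first claim is Lemma \ref{pulse} with $\phi=\phi'=0$, since $\tau_a$ commutes with $\Phi$.

Suppose now that $F$ is an interval. Choose a smooth $U_0$ of mean $-1$, supported in a compact interval $J$ inside the interior of $F$. For $0\le\sigma\le a/6$ solve
\[
U_\sigma=6UU_x,\quad U(0)=U_0,\qquad\qquad
P_\sigma=6(UP)_x-U_{xxx},\quad P(0)=p .
\]
If $a$ is small, then $U$ is smooth and $J-a\subset F$. Both equations conserve the mean. Outside $J$ we have $U=0$ and $P=p$.

We claim that, as $c\to\infty$,
\begin{equation}\label{wkb}
\Phi_{\sigma/c}(p+cU_0)-cU(\sigma)-P(\sigma)\to0\quad\text{in }L^2 .
\end{equation}
The function $q(\sigma)=\Phi_{\sigma/c}(p+cU_0)$ solves $q_\sigma=c^{-1}(6qq_x-q_{xxx})$. Let $\tilde p$ be smooth, with corresponding solution $\tilde P$. Then $\tilde q=cU+\tilde P$ solves the same equation up to an error $O(1/c)$. The $L^2$ energy estimate gives
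\[
\frac d{d\sigma}\|q-\tilde q\|\le3c^{-1}\|\tilde q_x\|_\infty\|q-\tilde q\|+O(1/c).
\]
Hence $\limsup_{c\to\infty}\|q-\tilde q\|\le C\|p-\tilde p\|$, with $C$ depending only on $U$. Also $\|P-\tilde P\|\le C\|p-\tilde p\|$. This proves \eqref{wkb}.

Apply Lemma \ref{pulse} with
\[
\phi=cU_0,\qquad \phi'=\tau_a\big(p-P(a/6)-cU(a/6)\big).
\]
These functions are supported in $F$ and have means $-c$ and $c$. As $s'\downarrow s$ in $E^*$, the state given by the lemma tends to $\Phi_{t-s}\tau_ap$, by \eqref{wkb}.
\end{proof}

\section{Global control of the KdV equation}\label{sec:global}

\subsection{Storing the mass in $F$}
When the control acts on a whole time interval, the excess mass of a trajectory can be kept in $F$.

\begin{proposition}\label{store}
Let $I=[t_0,t_1]\subset E$ with $|I|\le1$. Let $p$ solve \eqref{q} on $I$ with a control $f$, and suppose that $\av{p(t_0)}=\av{p(t_1)}=m$. Then $p(t_1)$ is an $H^{-1}$ limit of states reached from $p(t_0)$ by conservative controls on $I$.
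\end{proposition}

\begin{proof}
We use repeatedly that if an $H^1$ function is constant on $F$, then its derivative vanishes almost everywhere on $F$.

\emph{Step 1: approximate solutions.} Put $\beta=\mathbf 1_F/|F|$. There are $\beta_n\in H^3$ with $\beta_n'''\in L^2(F)$, $\int\beta_n=1$ and $\beta_n\to\beta$ in $L^2$. Indeed, let $\zeta\in L^2$ be orthogonal to every $H^3$ function whose third derivative lies in $L^2(F)$. Then $\zeta=\varphi'''$ with $\varphi$ constant on $F$. So $\zeta=0$ almost everywhere on $F$, and $\zeta\perp\beta$. This gives the approximation, and the integral is adjusted by adding a constant.

Let $p_n$ be smooth solutions with forces $f_n\to f$ in $L^2$ and data $p_n(t_0)\to p(t_0)$ of mean $m$. Put
\[
\xi=\int(p-m)\,dx,\qquad \xi_n=\int(p_n-m)\,dx,\qquad b=p-\xi\beta,\qquad b_n=p_n-\xi_n\beta_n .
\]
Then $\av{b_n}=m$ and $b_n\to b$ in $C(I;L^2)$. Moreover, $b=p$ at $t_0$ and at $t_1$. In $L^2(I;H^{-2})$,
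\[
\mathcal Kb_n+\xi_n\beta_n'''=f_n-\xi_n'\beta_n+3(p_n^2-b_n^2)_x\longrightarrow f-\xi'\beta+3(p^2-b^2)_x .
\]
Since $p^2-b^2$ vanishes off $F$, the limit annihilates every element of $L^2(I;H^2)$ that is constant in $x$ on $F$. By the Hahn--Banach theorem, it lies in the closure of the conservative controls. Hence there are conservative controls $h_n$ such that
\[
e_n:=h_n-\mathcal Kb_n\to0\quad\text{in }L^2(I;H^{-2}).
\]
Each $e_n$ belongs to $L^2(I\times\T)$ and has zero spatial mean.

\emph{Step 2: feedback.} Fix a large $\kappa$ for Proposition \ref{obs} with $B=1$. Let $\gamma$ be small. Choose $\rho=\rho_n\to0$ so that $\rho^2\big(\|\partial_xb_n\|_{L^\infty_{t,x}}+\|e_n\|_{L^2_{t,x}}\big)\to0$. Solve
\[
\mathcal Kq=h_n+H'',\qquad H=T_\rho d,\qquad d=q-b_n,\qquad q(t_0)=p(t_0).
\]
The force is a conservative control, $\|d(t_0)\|\to0$, and
\[
d_t+d_{xxx}-6dd_x=H''+g,\qquad g=e_n+6(b_nd)_x .
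\]
Write $H''+g=\mathcal H_{xx}$ with $\av{\mathcal H}=0$. We argue on the maximal interval $[t_0,t]$ on which $\|w_\kappa(d)\|\le\gamma$ and $\Gamma=\|\mathcal H\|_{L^2_{t,x}}\le1$. Write $V=V_\rho(d)$. In the rest of the proof, $C$ is independent of $\gamma$ and $n$, and $C_\gamma$ is independent of $n$.

The set $\{b_n(t)\}$ is precompact in $L^2$. Splitting its elements into a part bounded in $H^1$ and a part small in $L^2$ gives
\[
\|g\|_{H^{-2}}\le\|e_n\|_{H^{-2}}+\gamma\|d\|+C_\gamma V^{1/2}.
\]
By \eqref{g3}, $|\int Zg|\le C\|d\|\|g\|_{H^{-2}}$. Also $2\int dg\le6\|\partial_xb_n\|_\infty\|d\|^2+2\|d\|\|e_n\|$. Together with \eqref{desc}, these bounds give, as $n\to\infty$,
\begin{equation}\label{tr1}
\sup_{[t_0,t]}V+\int_{t_0}^t\|d\|_{L^2(F_\rho)}^2\le C\gamma\int_{t_0}^t\|d\|^2+C_\gamma\int_{t_0}^tV+o(1).
\end{equation}
Lemma \ref{T} and the bound on $g$ give
\begin{equation}\label{tr2}
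\Gamma^2\le C\int_{t_0}^t\|d\|_{L^2(F_\rho)}^2+C\gamma^2\int_{t_0}^t\|d\|^2+C_\gamma\int_{t_0}^tV+o(1).
\end{equation}
By Proposition \ref{obs},
\[
\int_{t_0}^t\|d\|^2\le C\Big(\int_{t_0}^t\|d\|^2_{L^2(F_\rho)}+\sup_{[t_0,t]}V+\Gamma^2\Big).
\]
For $\gamma$ small, the three inequalities yield
\[
\sup_{[t_0,t]}V+\Gamma^2\le C_\gamma\int_{t_0}^tV+o(1).
\]
By Gronwall's lemma the left side is $o(1)$. Hence the maximal interval is $I$ for large $n$, and $d(t_1)\to0$ in $H^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proposition}\label{near}
Let $q_0\in L^2$, $m\in\R$ and $\delta_0>0$. There is a control such that the solution of \eqref{q} with $q(0)=q_0$ satisfies
\[
\av{q(T)}=m,\qquad \|q(T)-m\|<\delta_0 .
\]
If $\av{q_0}=m$, the control can be chosen conservative in cases {\rm(a)} and {\rm(b)}. It can also be chosen conservative if $\|q_0-m\|_{H^{-1}}$ is small in terms of $\delta_0$, $m$, $E$ and $F$.
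\end{proposition}

\begin{proof}
Choose an interval $I=[t_0,t_1]$ as in Proposition \ref{reg}, with $B=\eta=1$, such that $|E\cap(0,t_0)|>0$. In case (b), choose it so that $E\cap(0,t_0)$ contains an interval. The free flow conserves $\|q-m\|$ and $\En_\kappa(q-m)$. By Proposition \ref{reg} and Lemma \ref{kick}(i), it is therefore enough to reach, by time $t_0$, a state of mean $m$ that is sufficiently close to $m$ in $H^{-1}$. This already proves the last assertion.

For $\phi\in L^2(F)$ the map $p\mapsto p+\phi$ is realizable. By Proposition \ref{translate} and composition, so is
\[
p\mapsto p+\sum_{j=1}^k\tau_{a_j}\phi_j,\qquad \phi_j\in L^2(F),\ a_j\in\R .
\]
In case (a) this map is conservatively realizable when all $\phi_j$ have mean zero.

For each integer $n\ne0$, the function $e^{inx}$ is not almost everywhere constant on $F$. So some mean-zero $\phi\in L^2(F)$ has $\hat\phi(n)\ne0$. It follows that the above sums are dense in $L^2$. Those with mean-zero $\phi_j$ are dense among the functions of mean zero.

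Take $s<s'<t_0$ in $E^*$, put $p=\Phi_sq_0$, and approximate $m-p$ by such sums. We obtain $m\in\mathcal R(p;s,s')$. A kick at time $s'$ by a small multiple of $\mathbf 1_F$ makes the mean exactly $m$. This proves the first assertion. In case (a) with $\av{q_0}=m$ we obtain $m\in\mathcal R^0(p;s,s')$, and no correction is needed.

In case (b), apply the first assertion on an interval contained in $E\cap(0,t_0)$, of length at most $1$. Then apply Proposition \ref{store} to the resulting trajectory.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $0<T_1<T_2<T$ so that $E$ has positive measure in each of the three resulting intervals. In case (b), choose them so that each of the three parts of $E$ contains an interval. Put $q_j=-u_j/6$ and $m=\av{q_0}$. Let $\delta_0$ be given by Theorem \ref{local} below, on the interval $[T_1,T_2]$.

Proposition \ref{near} steers $q_0$, on $[0,T_1]$, to a state of mean $m$ within $\delta_0$ of $m$ in $L^2$. Equation \eqref{q} is invariant under $(t,x,f)\mapsto(T-t,-x,-f)$. Applying Proposition \ref{near} to the reflected sets gives a second such state, which can be steered to $q_1$ on $[T_2,T]$. Theorem \ref{local} joins the two states on $[T_1,T_2]$.

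In cases (a), (b) and (c), all three controls are conservative. A conservative force $f$ supported in $E_T\times F$ equals $\mathcal L(|F|f)$.
\end{proof}

\appendix
\section{The local theorem}

\begin{theorem}[{\cite[Theorem 1.1]{NWX}}]\label{local}
For every $m\in\R$ there is $\delta_0>0$ such that any two states of mean $m$, each within $\delta_0$ of $m$ in $L^2$, are joined on $[0,T]$ by a solution of \eqref{q} with a conservative control.
\end{theorem}

The proof in \cite{NWX} combines duality with a contraction in Bourgain spaces. It rests on the inequality
\begin{equation}\label{lin}
\|\varphi\|^2\le C\int_E\int_F|z-\av z_F|^2\,dx\,dt,\qquad z(t)=\tau_{6mt}e^{-t\partial_x^3}\varphi,\quad\av\varphi=0 .
\end{equation}
In \cite{NWX} this inequality is written out for $m=0$. The argument there uses that $l^3-k^3=\alpha$ has at most two integer solutions, which fails for $\alpha=1729$. We therefore give a derivation of \eqref{lin} that avoids this count and covers every $m$.

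By \cite[Proposition 1.5]{NWX}, which also follows from Miheev's theorem,
\[
\|\varphi\|\le C_G\|e^{-t\partial_x^3}\varphi\|_{L^2(G)}
\]
for every $G\subset[0,T]\times\T$ of positive measure. Shearing $G$ gives the same inequality for $z$. The map $\varphi\mapsto\av z_F\in L^2(0,T)$ is Hilbert--Schmidt, because the Fourier coefficients of $\mathbf 1_F$ are square summable.

By compactness, it remains to show that $z=\av z_F$ on $E\times F$ forces $\varphi=0$. In that case $\tau_az-z$ vanishes on $E\times(F\cap(F-a))$. This set has positive measure for small $a$. Hence $\tau_a\varphi=\varphi$ for all small $a$, and $\varphi=0$.

\end{document}
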